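\documentclass[oneside,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sP}{\mathsf P}
\newcommand{\ngl}{O(\varepsilon^\infty)}
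\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[KPZ fluctuations of sound in an anharmonic chain]{KPZ fixed point fluctuations for the sound modes of a low temperature anharmonic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Fermi--Pasta--Ulam--Tsingou chain in equilibrium at temperature $T$, with a thermostat that conserves momentum. Nonlinear fluctuating hydrodynamics predicts that its two sound waves decouple and that each belongs to the KPZ class. We prove this as $T\to0$ on every polynomial time scale beyond the crossover time $T^{-2}$: the two height functions converge jointly to independent stationary KPZ fixed points. In particular, the integrated currents have Baik--Rains fluctuations and the sound peaks have the Pr\"ahofer--Spohn shape. We assume neither exact solvability nor a comparison principle for the chain. The main tools are a conservative change of variables that makes the Gibbs measure Gaussian, and a subelliptic estimate with the KPZ exponent for the stochastic Burgers semigroup.
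\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{S1}

\subsection{The anharmonic chain}
Theorem \ref{main} below identifies the large-scale fluctuations of a cold chain of anharmonic oscillators. The chain conserves length and momentum. These combine into two sound modes, which travel in opposite directions and interact with each other as strongly as with themselves. We show that after a time $t$ each mode is correlated over distances of order $t^{2/3}$, that its scaling limit is the Kardar--Parisi--Zhang (KPZ) fixed point, and that the two limits are independent.

\subsubsection{Background and literature}
For solvable systems with one conservation law, the KPZ predictions are now theorems. The transversal exponent $2/3$ was obtained from Gibbs resampling by Corwin and Hammond \cite{CH} for the KPZ equation, and by Corwin and Dimitrov \cite{CD} for ASEP and the stochastic six vertex model. The KPZ fixed point was constructed in \cite{MQR}. Convergence to it is treated in \cite{QS,Vir,Wu} for the KPZ equation, in \cite{QS} for exclusion processes, and in \cite{ACH} for both models of \cite{CD}.

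Mechanical systems have several conservation laws. Van Beijeren \cite{vB} and Spohn \cite{Sp} predicted that their sound modes nevertheless follow the KPZ scaling theory. The argument rests on a \emph{decoupling hypothesis}: modes with different velocities should become independent at large scales. The standard test case is the Fermi--Pasta--Ulam--Tsingou chain, and \cite{LLP} reviews the evidence.

The rigorous results are of two kinds. For one solvable two-species exclusion process, exact formulas give a product of a Gaussian and a Tracy--Widom law \cite{CGHSU}. For weakly nonlinear systems, one derives stochastic Burgers equations on the first time scale at which the nonlinearity is felt; see \cite{ABGS} for oscillator models and \cite{BFS,CGMO,DS} for particle systems. For our chain this crossover time is $T^{-2}$, and the KPZ exponents appear only after it. To our knowledge, neither the fixed point nor the decoupling has been established for an anharmonic chain at times polynomially larger than the crossover time.

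\subsubsection{Our main results}
Let $V$ be a smooth potential with
\[
V(0)=V'(0)=0,\qquad V''(0)=1,\qquad V'''(0)\ne0,\qquad V(r)\ge c_0\min(r^2,|r|)
\]
for some $c_0>0$. Examples are the Toda potential and the $\alpha$--$\beta$ potentials with a unique global minimum at $0$. Particles with momenta $p_x$ sit at $x\in\Z/N\Z$, and springs with stretches $r_y$ sit at the half-integers. Write $\partial f(x)=f(x+\frac12)-f(x-\frac12)$. For a fixed $\gamma>0$ the dynamics is
\begin{equation}\label{chain}
dr=\partial p\,dt,\qquad dp=\partial\big(V'(r)\,dt+\gamma\,\partial p\,dt+\sqrt{2\gamma T}\,dB\big),
\end{equation}
where the $B_y$ are independent Brownian motions. We start from the invariant product measure, whose density is proportional to $\exp(-\sum(p^2/2+V(r))/T)$. The speed of sound is $c=(T/\Var r_y)^{1/2}$.

Let $Q_x$ be the displacement of particle $x$, and let $P_y$ be the impulse transmitted through spring $y$. We normalize them by $Q_0(0)=P_{1/2}(0)=0$ and
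\[
\partial Q=\frac{r-\E r}{\sqrt{\Var r}},\quad dQ=\frac{p\,dt}{\sqrt{\Var r}},\qquad
\partial P=\frac p{\sqrt T},\quad dP=\frac{(V'(r)+\gamma\,\partial p)\,dt+\sqrt{2\gamma T}\,dB}{\sqrt T}.
\]
Given a time scale $t$, put
\[
L=\big(\tfrac12|V'''(0)|\sqrt T\,t\big)^{2/3}.
\]
For $\sigma\in\{+,-\}$, $\tau\ge0$ and $x\in\R$ define
\[
\fh^T_\sigma(\tau,x)=-\sigma\sgn V'''(0)\;L^{-1/2}\,(Q-\sigma P)_{\sigma c\tau t+xL}(\tau t),
\]
where positions are rounded to the nearest site. Let $\fh$ be the KPZ fixed point of \cite{MQR}, started from a two-sided Brownian motion with diffusion coefficient $2$.

\begin{theorem}\label{main}
Fix $A<\infty$. Let $T\to0$, and let $t=t(T)$ and the odd integer $N=N(T)$ satisfy
\[
T^2t\to\infty,\qquad t^{10}\le N\le T^{-A}.
\]
Then $(\fh^T_+,\fh^T_-)$ converges, in the sense of finite-dimensional distributions in $(\tau,x)$, to a pair of independent copies of $\fh$.
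\end{theorem}

The theorem covers $t=T^{-a}$ for every $a>2$. Equivalently, the strength $\sqrt T$ of the anharmonicity may be $L^{-\theta}$ for any $\theta\in(0,\frac12)$, whereas the stochastic Burgers regime is $\theta=\frac12$.

Let $u_\sigma=\partial(Q-\sigma P)/\sqrt2$ be the two sound modes. Let $f_{\rm KPZ}$ be the scaling function of \cite{PS}, so that $2f_{\rm KPZ}$ is the two-point function of $\partial_x\fh$ at time $1$.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main}, the variables $\fh^T_\pm(1,0)$ converge to independent Baik--Rains variables. Moreover, for $\varphi_1,\varphi_2\in C_c^\infty(\R)$,
\[
\frac1L\sum_{x,y}\varphi_1\Big(\frac{x-\sigma ct}L\Big)\varphi_2\Big(\frac yL\Big)\,\E[u_\sigma(x,t)u_{\sigma'}(y,0)]\to{\bf 1}_{\sigma=\sigma'}\iint\varphi_1(x)\varphi_2(y)f_{\rm KPZ}(x-y)\,dx\,dy .
\]
\end{corollary}

These results fall short of the full prediction of \cite{vB,Sp} in two ways. We do not treat $t\to\infty$ at a fixed temperature. Also, our thermostat does not conserve energy, so there is no heat mode.

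\subsection{Gaussian coordinates and a subelliptic estimate}
We compare the chain with two independent Burgers equations through their generators. Comparisons by Dirichlet forms go back, in this subject, to \cite{QV,QS}. Two obstacles arise here.

\subsubsection{The invariant measures differ}
On our scales the Gibbs measure is far from Gaussian in total variation. We map it to a Gaussian measure by Moser's method \cite{Mo}, using a flow that respects the conservation laws. The vector field is assembled scale by scale from Stein kernels, in the spirit of the dyadic block replacements of \cite{GJ}. The Poisson structure of the chain is constant, so its image under the flow is explicit. This leaves a Gaussian model with a quadratic drift.

\subsubsection{The coupling is large compared with the viscosity}
At wave number $k$ the viscosity acts at rate $k^2$, while the coupling between the modes acts at rate $\sqrt T|k|^{3/2}$. The Dirichlet form therefore cannot control the coupling. Our main technical result, Theorem \ref{sub}, shows that the Burgers semigroup dissipates at the larger rate, up to a factor $T^{o(1)}$. The estimate holds for arbitrary functions of the field.

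Its proof is a resampling argument, and it uses the local Brownian regularity that is the subject of \cite{CH,CD}. Condition on the initial height at the points of a grid. After a sufficiently long time, a given cell has probably lost all influence on the solution. The bridges in all such cells can be resampled without changing the outcome, so any dependence on them has been dissipated.

Once this is known, the oscillating part of the coupling is removed by a normal form, as in \cite{Sh}. The rest is small by graded sector estimates of the type used in \cite{SVY,GP}.

\subsubsection*{Outline}
Section \ref{S2} introduces the three models that we compare. Section \ref{S3} states the technical results and deduces Theorem \ref{main}. The Gaussian coordinates are built in Section \ref{S4}, the subelliptic estimate is proved in Section \ref{S5}, and the modes are decoupled in Section \ref{S6}. Section \ref{S7} is an appendix, which deals with the absence of noise in the equation for $r$.

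\section{Three stochastic models}\label{S2}
In this section we normalize the chain, collect the facts that we need about the Burgers equation, and define a model that lies between the two.

Throughout, $\ep=\sqrt T$ and $\fl=\log(1/\ep)$. Constants may depend on $V,\gamma,A$ and on the finitely many points at which we observe the heights. Our assumptions give
\[
L\ep^2\to\infty,\qquad t\asymp L^{3/2}/\ep,\qquad N\le\ep^{-2A}.
\]
We write $a\prec b$ if, for each $\delta>0$, we have $a\le\ep^{-\delta}b$ for all small $\ep$. A quantity is \emph{negligible}, or $\ngl$, if it is $O(\ep^m)$ for every $m$. We use $|\cdot|$ for Euclidean norms and $\|\cdot\|$ for $L^2$ and operator norms.

\subsection{The normalized chain}
Put $q=(r-\E r)/\sqrt{\Var r}$, divide $p$ by $\ep$, and multiply time by $c$. The new time is called $s$. Let $\varrho=e^{-W}$ be the density of $q_y$, let $\varrho_1$ be the standard Gaussian density, and put $\nu=\gamma/(2c)$. Then \eqref{chain} becomes
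\begin{equation}\label{chain2}
dq=\partial p\,ds,\qquad dp=\partial\big(W'(q)\,ds+2\nu\,\partial p\,ds+2\sqrt\nu\,dB\big).
\end{equation}
By Laplace's method, $c\to1$ and
\[
\kappa:=-\tfrac12\E q_y^3=\tfrac12\ep V'''(0)+O(\ep^2).
\]

\begin{lemma}\label{trunc}
After a negligible change, in total variation, of the law of the process on $[0,Ct]$, we may assume the following. The density $\varrho$ has mean $0$ and variance $1$, and $\varrho=(1+w)\varrho_1$, where $w$ is supported in $[-2\fl,2\fl]$ and $\|w^{(j)}\|_\infty\le\ep\fl^{C_j}$ for each $j\ge0$.
\end{lemma}
\begin{proof}
By Taylor expansion, $\varrho/\varrho_1-1$ satisfies the stated bounds on $[-2\fl,2\fl]$. All moments of $\varrho$ outside $[-\fl,\fl]$ are negligible. Cut off $\varrho/\varrho_1-1$ smoothly between $\fl$ and $2\fl$. Then restore the moments of order $0,1,2$ by adding a negligible combination of three fixed bump functions. This changes the initial law negligibly, and it changes $W'$ negligibly on $[-\fl,\fl]$.

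The modified stationary process keeps all $|q_y|\le\fl$ up to time $Ct$, outside an event of negligible probability. This follows from $dq=\partial p\,ds$ and a union bound over a fine grid of times. The change of drift lies in the range of the noise, so Girsanov's theorem finishes the proof.
\end{proof}

From now on we make this assumption. In particular $\|W''-1\|_\infty+\|W'''\|_\infty\prec\ep$.

Write $u=(q,p)$ and let $\mu$ be its invariant law. The operator $\partial$ is antisymmetric, with symbol $2i\sin(k/2)$ for $|k|<\pi$. Put $\Lambda=|\partial|$, and let $\partial^{-1}$ act on the mean zero part of a vector. Let $D$ be the gradient in $u$. Then
\[
\nabla=(\nabla_Q,\nabla_P)=-\partial D
\]
is the gradient with respect to the heights. For $\alpha\in\{0,1\}$ define
\[
\cL_\alpha=p\cdot\nabla_Q+W'(q)\cdot\nabla_P-\nu(1-\alpha)\nabla_Q^*\nabla_Q-\nu(1+\alpha)\nabla_P^*\nabla_P ,
\]
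with adjoints in $L^2(\mu)$. The generator of \eqref{chain2} is $\cL_1$, and $\cL_0$ shares the noise equally between $q$ and $p$. Let $\sJ$ exchange the two components of a vector and remove their means. Integration by parts gives
\begin{equation}\label{form}
\la f,\cL_0g\ra_\mu=\la\nabla f,(\Omega-\nu)\nabla g\ra_\mu,\qquad\Omega=\sJ\partial^{-1}.
\end{equation}

\subsection{The stochastic Burgers equation}\label{S2.2}
Let $\lambda=\kappa/(2\sqrt2)$. Consider the two independent KPZ equations
\begin{equation}\label{kpz}
\partial_sH_\sigma=-\sigma\partial_xH_\sigma+\nu\partial_x^2H_\sigma-\sigma\lambda(\partial_xH_\sigma)^2+\sqrt{2\nu}\,\dot B_\sigma ,\qquad\sigma=\pm ,
\end{equation}
centered to have mean zero. The noises are $N$-periodic, and $u_\sigma=\partial_xH_\sigma$ is a white noise on $\R/N\Z$ at each time. Let $\sP_s$ be the semigroup of $(u_+,u_-)$.

We label Fourier modes by $j=(\sigma_j,k_j)$ with $k_j\in(2\pi/N)\Z$. Write $u_j$ for the normalized Fourier coefficients, and $a_j^\dagger,a_j$ for the creation and annihilation operators on Gaussian $L^2$. Let $\cN=\sum a_j^\dagger a_j$ be the degree in the Wiener chaos, and let $\cS=\sum k_j^2a_j^\dagger a_j$.

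A \emph{triad} is a triple of labels with $k_1+k_2=k_3$. We put $k_*=\max|k_i|$. A triad is \emph{pure} if $\sigma_1=\sigma_2=\sigma_3$, and \emph{mixed} otherwise. The quadratic vector field with \emph{amplitude} $\mathsf x$ is
\[
\cX=N^{-1/2}\sum\mathsf x(1,2;3)\,u_1u_2\frac{\partial}{\partial u_3},\qquad\text{with creation part}\qquad\cX_+=N^{-1/2}\sum\mathsf x(1,2;3)\,a_1^\dagger a_2^\dagger a_3 .
\]
If $\cX$ is antisymmetric in $L^2$, then $\cX=\cX_+-\cX_+^*$.

The generator of \eqref{kpz} is $\cL_B=\cZ-\nu\cS+\cB$. Here $\cZ$ generates the translation of $u_\sigma$ at velocity $\sigma$. The operator $\cB$ is antisymmetric, and its amplitude $\mathsf b$ is $-i\sigma\lambda k_3$ on pure triads and $0$ on mixed ones.

We use the following known facts. In (B2) and (B3) we take one mode in its moving frame, and $b$ is the coefficient of $(\partial_xH)^2$ divided by $\nu$.

\begin{itemize}
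\item[(B1)] The stationary Galerkin approximations converge in law to $(u_+,u_-)$ \cite{GP0,GP}. Consequently $\sP_s^*$ is obtained by reversing the signs of $\cZ$ and $\cB$, and $2\nu\int_0^\infty\la\sP_sg,\cS\sP_sg\ra\,ds\le\|g\|^2$.

\item[(B2)] Up to a deterministic factor, $e^{bH(s,y)}=\int_\R Z_s(x,y)e^{bH(0,x)}dx$. The kernel $Z_s$ is positive and depends only on the noise. By the Karlin--McGregor formula, $Z_s(x',y)/Z_s(x,y)$ is nondecreasing in $y$ when $x'>x$.

\item[(B3)] Suppose that $R\ep^2\to\infty$ and $s\sim R^{3/2}/\ep$. On $[-R,R]$, the function $b^{-1}\log Z_s(\cdot,0)$ is the sum of an affine function and a bridge. The slope is $O(R^{-1/2})$ in probability, and the law of the bridge is contiguous with respect to that of a standard Brownian bridge \cite[Theorem 1.2]{CH}.

\item[(B4)] The field $-\sigma\sgn(\lambda)\sqrt{2/L}\,\big(H_\sigma(c\tau t,\sigma c\tau t+xL)-H_\sigma(0,0)\big)$ converges to $\fh(\tau,x)$ in finite-dimensional distributions \cite{Wu}; see also \cite{QS,Vir}.
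\end{itemize}

The references prove (B3) and (B4) on the line. They carry over to our ring for $s\le N^{1/5}$. Indeed, identify the two noises on $[-N/2,N/2]$. The polymer paths that leave this interval contribute at most $\exp(-N^2/(Cs))$ in expectation, while the partition functions involved exceed $\exp(-s^2)$ with high probability.

\subsection{Gaussian chains}
We identify a lattice configuration with its trigonometric interpolation. The lattice Gaussian measure then becomes the law of the modes $|k|<\pi$ of $u_\pm=(q\mp p)/\sqrt2$. For lattice triads, the relation $k_1+k_2=k_3$ is understood modulo $2\pi$.

\begin{definition}\label{defG}
A \emph{Gaussian chain} is a stationary diffusion of the modes $|k|<\pi$ with generator $\cL_G=\cZ-\nu\cS+\cX$, where $\cX$ is an antisymmetric quadratic vector field whose amplitude satisfies
\begin{enumerate}
\item $|\mathsf x|\le C\ep|k_3|$ on all triads;
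\item $|\mathsf x-\mathsf b|\le C\ep^2|k_3|$ on pure triads with $N^{-1/2}\le k_*\le\ep$.
\end{enumerate}
\end{definition}
Such a field conserves $|u|^2$, so the diffusion does not explode. Note that mixed triads may be as strong as pure ones.

\section{Main technical results}\label{S3}
In this section we state the subelliptic estimate and three comparison results. We then deduce Theorem \ref{main} from the comparisons.

\subsection{The subelliptic estimate}
Put $\cH_0=\cS+\ep\cS^{3/4}$ and $\cH=\cH_0+1/t$. For functions of a time $s\in[0,Ct]$ define
\[
\|\psi\|_\pm^2=\int\la\psi_s,\cH^{\pm1}\psi_s\ra\,ds .
\]

\begin{theorem}\label{sub}
\begin{enumerate}
\item If $\|g\|_{L^4}\le\ep^{-C}$, then $\|\sP_\cdot g\|_++\|\sP^*_\cdot g\|_+\prec\|g\|+\ngl$.
\item Let $\psi_s$ be a function of the modes $|k|<\pi$, differentiable in $s$, with exponentially decaying chaos expansion and $\sup_s\|\psi_s\|_{L^4}\le\ep^{-C}$. Then
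\[
\|\psi-\sP_\cdot\psi_0\|_++\sup_s\|\psi_s-\sP_s\psi_0\|\prec\|(\partial_s-\cL_B)\psi\|_-+\ngl .
\]
\end{enumerate}
\end{theorem}

\subsection{Comparison of the three models}
Fix $J$, times $0\le s_1<\dots<s_J\le Ct$, and observables
\begin{equation}\label{obs}
\Phi_j(u)=\cos(\zeta_j\cdot u+\alpha_j),
\end{equation}
where both components of $\zeta_j$ have mean zero and $\|\partial\zeta_j\|_{\ell^1}\le CL^{-1/2}$. By Parseval's identity, $|\Lambda^{1/2}\zeta_j|\prec L^{-1/2}$. For the stationary process with generator $\cL$ put
\[
\cC(\cL)=\E\prod_j\Phi_j(u(s_j)).
\]

The \emph{forward function} $f_s$ starts from $1$, solves $\partial_sf=\cL^*f$, and is multiplied by $\Phi_j$ at time $s_j$. The \emph{backward function} $g_s$ is defined in the same way, backwards in time and with $\cL$. Both are bounded by $1$. If $f$ is built from $\cL$ and $g$ from $\cL'$, and the two have the same invariant measure, then
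\begin{equation}\label{tele}
\cC(\cL)-\cC(\cL')=\int\frac d{ds}\la f_s,g_s\ra\,ds .
\end{equation}

\begin{proposition}\label{P1}
We have $\cC(\cL_1)-\cC(\cL_0)\to0$. Moreover, the forward function of $\cL_0$ satisfies $\int\|\Lambda^{1/2}\nabla f_s\|^2ds\to0$.
\end{proposition}

\begin{proposition}\label{P2}
There is a Gaussian chain, not depending on the observables, such that $\cC(\cL_0)-\cC(\cL_G)\to0$.
\end{proposition}

In each model, let $h_\sigma(s,\cdot)$ be the mean zero primitive of the mean zero part of $u_\sigma(s)$. Its lattice and continuum versions differ by $O(1)$ in $L^2$. Consider the finite family
\begin{equation}\label{fam}
L^{-1/2}\big(h_\sigma(s_j,\sigma s_j+x_iL)-h_\sigma(0,0)\big).
\end{equation}

\begin{proposition}\label{P3}
For any Gaussian chain, the characteristic function of the family \eqref{fam} differs by $o(1)$ from the one for the Burgers equations \eqref{kpz}.
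\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
The family \eqref{fam} differs from the true height differences only through ring averages: those of the conserved fields, and those of the time-integrated currents. By stationarity, these terms are $O(tN^{-1/2})$ in $L^2$ for the chain. The same bound holds for \eqref{kpz} by the It\^o trick \cite{GP0}. It is therefore enough to study \eqref{fam}.

Its characteristic function is a finite linear combination of correlations $\cC$ with observables as in \eqref{obs}. Propositions \ref{P1}--\ref{P3} show that it has the same limit as for the Burgers equations. Now (B4) gives the theorem.

The law of $\fh(1,0)$ is the Baik--Rains law. At a fixed time the increments of $Q$ and $P$ are independent, with bounded fourth moments. Hence the smeared fields in Corollary \ref{cor} are approximated in $L^2$ by finite combinations of heights, and their products are uniformly integrable. This gives the corollary.
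\end{proof}

\section{Gaussian coordinates}\label{S4}
In this section we prove Proposition \ref{P2}. The momenta are already Gaussian, so only $q$ has to be moved.

\subsection{A conservative vector field}
For $\theta\in[0,1]$ let $\varrho_\theta=(1-\theta)\varrho+\theta\varrho_1$, and let $\mu_\theta$ be the corresponding product measure. Each $\varrho_\theta$ has mean $0$ and variance $1$. Put $\xi=-\varrho_\theta'/\varrho_\theta$ and
\[
d^*\phi=\xi\phi-\phi',\qquad\delta_\theta v=\sum_y\Big(\xi(q_y)v_y-\frac{\partial v_y}{\partial q_y}\Big).
\]
Since $|\xi'-1|\le\frac12$, every centered Lipschitz function $\phi$ equals $d^*\hat\phi$, where the Stein primitive $\hat\phi$ satisfies $\|\hat\phi\|_\infty+\|\hat\phi'\|_\infty\le C\|\phi'\|_\infty$. We have $\hat\xi=1$ and $\E\hat\phi=\E[q\phi]$. In particular, the Stein primitive of $q-\xi$ is centered.

Define
\[
\eta(q)=\frac1{2\varrho_\theta(q)}\int_q^\infty(q'-q)^2(\varrho_1-\varrho)(q')\,dq'.
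\]
The moments of $\varrho$ and $\varrho_1$ agree up to order two. Hence $\eta$ is supported in $[-2\fl,2\fl]$, and it is $O(\ep\fl^C)$ together with its derivatives. Also
\[
(d^*)^3\eta=\partial_\theta\log\varrho_\theta,\qquad\E\eta=\kappa/3 .
\]

For a lattice interval $I$, write $\phi(I)$ for the average of $\phi(q_y)$ over $y\in I$. Let $\phi$ range over the five centered functions $q$, $\xi$, $q-\xi$, $\widehat{q-\xi}$ and $(\eta-\kappa/3)/\ep$. Call $q$ \emph{$(\theta,a)$-typical} if $|\phi(I)|\le a\fl^{C_0}|I|^{-1/2}$ for all these $\phi$ and all $I$. We fix $C_0$ so large that, by sub-Gaussian concentration, $q$ is $(\theta,1)$-typical outside a $\mu_\theta$-negligible set.

\begin{lemma}\label{field}
There are $\beta_\theta=\beta^0+\beta_\theta'$ and $\vartheta_\theta$ such that
\begin{equation}\label{div}
\delta_\theta(\partial\beta_\theta)=\sum_y\partial_\theta\log\varrho_\theta(q_y)-\vartheta_\theta
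\end{equation}
and the following hold.
\begin{enumerate}
\item On $(\theta,3)$-typical configurations, $|\beta_\theta'|_\infty+\|D\beta_\theta'\|\prec\ep$ and $|\vartheta_\theta|+|D\vartheta_\theta|\prec N^{-1/2}$.
\item The quadratic field $\beta^0$ is a sum, over dyadic $r\le N$, of at most three terms of the form $\frac\kappa3\,\omega_r*\big(q(I+\cdot)\,q(I'+\cdot)\big)$. Here $|I|,|I'|\asymp r$, $\|\omega_r\|_{\ell^1}\le Cr$ and $\|\partial\omega_r\|_{\ell^1}\le2$.
\item We have $\delta_1(\partial\beta^0)=\frac\kappa3(C_{\rm bot}-C_{\rm top})$. Both cubic forms have the shape $\sum_x\prod_{i=1}^3q(I_i+x)$. The intervals are three distinct sites at bounded distance for $C_{\rm bot}$, and have length of order $N$ for $C_{\rm top}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We split the proof into three steps.

\step1 A \emph{term} is a sum $\sum_x\prod_i\phi_i(I_i+x)$ with disjoint intervals $I_i$. Suppose that $\phi_1=d^*\hat\phi_1$, and let $I'$ be disjoint from all the $I_i$. Put $c_x=\prod_{i\ge2}\phi_i(I_i+x)$ and
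\[
v=\sum_xc_x\,\frac1{|I_1|}\sum_{y\in I_1+x}\hat\phi_1(q_y)\Big({\bf 1}_y-\frac{{\bf 1}_{I'+x}}{|I'|}\Big).
\]
The coefficient $c_x$ does not depend on the variables in $(I_1\cup I')+x$. Therefore
\[
\delta_\theta v=\sum_xc_x\big[\phi_1(I_1+x)-\hat\phi_1(I_1+x)\,\xi(I'+x)\big].
\]
So, at the price of a divergence, we may replace the factor $\phi_1(I_1)$ by $\hat\phi_1(I_1)\xi(I')$. We call this a \emph{move}.

Our terms will have at most ten intervals. Hence a new interval of length $r$, disjoint from older ones of length at most $r$, can always be found in $[0,30r]$. Suppose that $|I_1|\asymp|I'|=r$. Then $v=\partial\beta$ with $\beta_z=\sum_xc_xb_{x,z}$, where $b_{x,z}$ vanishes for $|z-x|>30r$. Moreover, $|b_{x,z}|$ is at most $C/r$ times the largest partial sum of $\hat\phi_1(q_y)$ over $I_1+x$.

\step2 We claim that, on typical configurations,
\begin{equation}\label{harmless}
|\beta_z|\prec1,\qquad|\partial\beta_z/\partial q_y|\prec r^{-1}{\bf 1}_{|z-y|\le Cr}
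\end{equation}
for the following two kinds of move. Note that \eqref{harmless} implies $\|D\beta\|\prec1$.
\begin{itemize}
\item[(a)] The coefficient $c_x$ has three centered factors of length $\asymp r$, and its other factors are bounded and Lipschitz.
\item[(b)] The coefficient $c_x$ consists of two centered factors of length $\asymp r$, and $\hat\phi_1$ is centered.
\end{itemize}
In both cases $c_xb_{x,z}$ contains three factors of size $\prec r^{-1/2}$. The derivative in $q_y$ of any one factor, summed over $x$, is $\prec1$. At least two small factors remain, which proves the claim.

Consider now a \emph{quartic} term, meaning one with four centered factors of comparable length. Four moves of kind (a) replace these factors by averages of $\xi$, and leave bounded factors behind. Further moves of kind (a) double the lengths of the four averages of $\xi$, one at a time, until they reach the order $N$. The final term satisfies the bounds claimed for $\vartheta_\theta$. Thus every quartic term can be absorbed into $\beta'_\theta$ and $\vartheta_\theta$, provided that it carries a prefactor $\prec\ep$.

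\step3 Start from $\sum_y(d^*)^3\eta(q_y)$. Three moves between single sites turn it into a term $\eta\,\xi\,\xi\,\xi$, and their fields belong to $\beta'_\theta$. Writing $\eta=\kappa/3+(\eta-\kappa/3)$ leaves $\frac\kappa3\xi\xi\xi$ and a quartic term.

In a cubic term whose factors are averages of $q$ or $\xi$, we may exchange $q$ and $\xi$ in any factor. Indeed, a move of kind (b) turns the difference into a quartic term. We first use this to reach $\frac\kappa3C_{\rm bot}$. Then we double the three lengths repeatedly, by the sequence
\[
q(I)\ \to\ \xi(I)\ \to\ \xi(I')\ \to\ q(I').
\]
The field of the middle move is quadratic in $q$, does not depend on $\theta$, and has the form in (2). Let $\beta^0$ be the sum of these fields.

We end at $\frac\kappa3C_{\rm top}$, which we put into $\vartheta_\theta$. There are $O(\log^2N)$ other moves, each with a prefactor $\prec\ep$, and this gives (1). For $\theta=1$ we have $\xi=q$, so the middle moves telescope. This gives (3).
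\end{proof}

Put $B^0(q)=D\beta^0(q)$, which is linear in $q$. Its part at scale $r$ is a sum of products of three operators: convolution with $\omega_r$, multiplication by $\frac\kappa3q(I+\cdot)$, and averaging over $I'$. The average has norm at most $1$, and its product with $\Lambda$ has norm at most $C/r$. Hence, on typical configurations,
\begin{equation}\label{B0}
|\beta^0|_\infty+\|\Lambda^{1/2}B^0\|+\|B^0\Lambda^{1/2}\|\prec\ep .
\end{equation}
In the same way, $\|B^0(\partial v)\|\prec\ep|v|_\infty$ for every $v$.

\subsection{Proof of Proposition \ref{P2}}

\step1 We construct the change of variables. Solve $dq_\theta/d\theta=\partial\beta_\theta(q_\theta)$. By \eqref{div} and Liouville's formula, the logarithm of the density of the transported measure, relative to $\mu_\theta$, changes along a trajectory at rate $-\vartheta_\theta$. This density therefore stays below $2$ as long as the trajectory is typical.

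Let $\mathcal G$ be the set of starting points whose trajectories are $(\theta,2)$-typical for all $\theta$. Along such trajectories, the quantities defining typicality are $\ep^{-C}$-Lipschitz in $\theta$. A union bound over a fine grid of $\theta$, applied at the first exit, shows that $\mu(\mathcal G^c)$ is negligible.

Write $q_\theta=q+\partial\mathbf b_\theta(q)$ and $\mathbf B_\theta=D\mathbf b_\theta$. Then
\[
\frac d{d\theta}\mathbf B_\theta=\big(B^0(q_\theta)+D\beta_\theta'(q_\theta)\big)(1+\partial\mathbf B_\theta).
\]
Lemma \ref{field}, \eqref{B0} and Gronwall's inequality give, along typical trajectories,
\begin{equation}\label{flow}
|\mathbf b_\theta|_\infty+\|\Lambda^{1/2}\mathbf B_\theta\|+\|\mathbf B_\theta\Lambda^{1/2}\|\prec\ep,\qquad\|\mathbf B_1-B^0(q_1)\|\prec\ep .
\end{equation}
For the last bound we used $\|B^0(q_\theta-q_1)\|\prec\ep^2$ and $\|B^0\partial\mathbf B_\theta\|\prec\ep^2$.

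In particular the flow is $2$-Lipschitz near $\mathcal G$. So, for $C_1$ large, trajectories are $(\theta,3)$-typical on the support of
\[
\chi=\big(1-\ep^{-C_1}\operatorname{dist}(\cdot,\mathcal G)\big)_+ .
\]
On this support, $\Psi(q,p)=(q_1,p)$ is injective. It maps $\mu$ to $e^{\varpi}\circ\Psi^{-1}$ times the Gaussian measure, where $|\varpi|+|D\varpi|\prec N^{-1/2}$.

\step2 We transport the form \eqref{form}. Extend $\mathbf B=\mathbf B_1$ and $B^0$ by zero to the momenta, and put $\mathsf T=1+\mathbf B\partial$. Then $\nabla(g\circ\Psi)=\mathsf T^{\sf t}(\nabla g)\circ\Psi$, and
\[
\mathsf T\,\Omega\,\mathsf T^{\sf t}=\Omega+\mathbf B\sJ-\sJ\mathbf B^{\sf t}-\mathbf B\sJ\partial\mathbf B^{\sf t}.
\]
By \eqref{flow},
\begin{equation}\label{newform}
\big\|\mathsf T(\Omega-\nu)\mathsf T^{\sf t}-(\Omega-\nu+K\circ\Psi)\big\|\prec\ep,\qquad\text{where}\quad K=B^0\sJ-\sJ(B^0)^{\sf t}.
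\end{equation}

Define $\cX$ by $\la F,\cX g\ra=\la\nabla F,K\nabla g\ra$ in Gaussian $L^2$. The matrix $K$ is antisymmetric and linear in $u$, so $\cX$ is an antisymmetric quadratic vector field. To compute it, use $\nabla^*=-\partial u-\nabla$ and $\sum_x\nabla_x^*\beta^0_x=\delta_1(\partial\beta^0)$. The divergence of $B^0\sJ$ is $\sJ D\delta_1(\partial\beta^0)-\sJ\partial\beta^0$, and that of $-\sJ(B^0)^{\sf t}$ is $B^0\sJ\partial u$. Thus
\begin{equation}\label{X}
\cX=\Big[\frac\kappa3\sJ D(C_{\rm bot}-C_{\rm top})+\big(B^0\sJ\partial u-\sJ\partial\beta^0\big)\Big]\cdot\nabla .
\end{equation}

\step3 We check Definition \ref{defG}. The factor $\nabla$ in \eqref{X} contributes $O(|k_3|)$, so we need the symbol of the bracket.

In any triad, the two largest of the $|k_i|$ are comparable. By Lemma \ref{field}(2), the symbol of $\beta^0$ is therefore at most
\[
C\ep\sum_rr\min\big(1,(rk_*)^{-2}\big)\le C\ep/k_* .
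\]
The second term of \eqref{X} multiplies this symbol by a factor of modulus
\[
2\,\big|\sigma_1\sin(k_1/2)+\sigma_2\sin(k_2/2)-\sigma_3\sin(k_3/2)\big| .
\]
This factor is $O(k_*)$ always, and $O(k_*^3)$ on pure triads with $k_*\le\ep$.

The contribution of $C_{\rm top}$ has symbol $O(\ep\min(1,(Nk_*)^{-2}))$. The contribution of $C_{\rm bot}$ agrees, up to a relative error $O(k_*)$, with the height drift $dP=\kappa q^2ds$. Since $q=(u_++u_-)/\sqrt2$, the pure part of this drift is $-\sigma\lambda u_\sigma^2$. Both conditions of Definition \ref{defG} follow.

\step4 Let $f$ be the forward function of $\cL_0$, and let $g$ be the backward function of $\cL_G$. The energy identity gives $\int(\|\nabla f\|^2+\|\nabla g\|^2)ds\le C$. Put $F=(\chi fe^\varpi)\circ\Psi^{-1}$, extended by zero, so that
\[
\la\chi f,g\circ\Psi\ra_\mu=\la F,g\ra .
\]
On the support of $\chi$ we have $|\Phi_j\circ\Psi-\Phi_j|\le CL^{-1/2}|\mathbf b_1|_\infty=o(1)$. As in \eqref{tele}, it follows that
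\[
\cC(\cL_0)-\cC(\cL_G)=o(1)+\int\Big(\big\la\nabla f,(\Omega-\nu)\nabla(\chi\cdot g\circ\Psi)\big\ra_\mu-\la F,\cL_Gg\ra\Big)ds .
\]

In the first term, change variables and use
\[
\chi e^\varpi\nabla f=\mathsf T^{\sf t}(\nabla F)\circ\Psi-fe^\varpi(\nabla\chi+\chi\nabla\varpi).
\]
The terms containing $\nabla\chi$ live on $\mathcal G^c$, and they are negligible. The term containing $\nabla\varpi$ integrates to $\prec(t/N)^{1/2}$, because $|\Omega\nabla\varpi|\le|D\varpi|$. By \eqref{newform}, what remains is $\int\la\nabla F,(\Omega-\nu+K)\nabla g\ra ds+o(1)$.

The second term equals $\la\nabla F,(m\Omega-m^2\nu+K)\nabla g\ra$, where $m$ is the multiplier $k/(2\sin(k/2))$. The symbols of the two matrices differ by $O(|k|)$. The difference of the two terms is therefore at most $C\|\Lambda\nabla F\|\,\|\nabla g\|$. Its integral tends to zero by \eqref{flow} and the last statement of Proposition \ref{P1}.\qed

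\section{Proof of Theorem \ref{sub}}\label{S5}
We first show that structure below a length $\ell$ is lost within a time slightly larger than $\ell^{3/2}/\ep$. Theorem \ref{sub} then follows by summing over $\ell$.

\subsection{Resampling the cells without influence}

\begin{lemma}\label{loss}
Fix a small $\delta>0$. Let $\ep^{-2}\le\ell\le L$ with $N/\ell\in\mathbb N$, and put $R=\ell\ep^{-\delta}$ and $s_\ell=R^{3/2}/\ep$. If $\|g\|_{L^4}\le\ep^{-C}$, then
\begin{equation}\label{losseq}
\la g,\min(1,\ell^2\cS)g\ra\le C\big(\|g\|^2-\|\sP_{s_\ell}^*g\|^2\big)+\ngl .
\end{equation}
The same holds with $\sP$ in place of $\sP^*$.
\end{lemma}

\begin{proof}
By (B1) it is enough to treat $\sP^*$. We prove the bound with an error $\ep^m$, for an arbitrary fixed $m$. Truncating $g$ at a large power of $1/\ep$, we may assume that $|g|\le\ep^{-C}$.

The semigroup is a tensor product of two contractions, and translations are isometries. It therefore suffices to treat one mode in its moving frame. We may also assume $b>0$ in (B2). Note that $b\ell^{1/2}\ge1/C$.

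Divide the ring into \emph{cells} of length $\ell$. The \emph{skeleton} is the collection of increments of $H(0,\cdot)$ across the cells. Let $\bar H$ be the piecewise linear function that it determines. Given the skeleton, $H(0,\cdot)-\bar H$ consists of independent Brownian bridges.

By (B1) we can choose $s\in[s_\ell-1,s_\ell]$ such that $G=\sP_s^*g$ satisfies $\la G,\cS G\ra\le C\|g\|^2$. For a cell $I$, lifted to $\R$, put
\[
m_I(y)=\int_Ie^{b\bar H(x)}Z_s(x,y)\,dx .
\]
Call $I$ \emph{dead} if for every $y$ there is a cell $I'$ within distance $R$ of $I$ such that
\[
m_I(y)\le\exp(-b\ell^{1/2}\fl^3)\,m_{I'}(y).
\]
The set of dead cells depends only on the skeleton and the noise.

\step1 We show that, outside a set of skeletons whose probability is at most any prescribed power of $\ep$, each cell is dead with conditional probability at least $\frac12$.

Take $I=[0,\ell]$. By (B2), the ratio $m_{I'}(y)/m_I(y)$ is nondecreasing in $y$ if $I'$ lies to the right of $I$. It is nonincreasing if $I'$ lies to the left. So it is enough to find, for $y=0$, one suitable cell on each side. We treat the right side.

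Let $x_j=2^j\ell$, where $j$ ranges over the integers with $\ep^{-\delta/3}\le2^j\le\ep^{-2\delta/3}$. The number $j_0$ of these indices is of order $\delta\fl$. The Gaussian vector $((\bar H(x_j)-\bar H(0))/\sqrt{x_j})_j$ has a covariance matrix of bounded norm. For large $K_0$, its squared length exceeds $K_0^2j_0/2$ with probability at most $\exp(-K_0^2j_0/C)$.

Fix $K_0$ so large that this is below the required power of $\ep$, even after a union bound over the cells. Outside the exceptional set,
\[
|\bar H(x_j)-\bar H(0)|\le K_0\sqrt{x_j}
\]
for all $j$ in a set $\mathcal J$ containing at least half of the indices. We may also assume that all increments in the skeleton are at most $\ell^{1/2}\fl$ in absolute value.

Let $Y$ be a standard Brownian bridge on $[-R,R]$. The events
\[
\{Y(x_j)-Y(0)\ge3K_0\sqrt{x_j}\},\qquad j\in\mathcal J,
\]
have probabilities bounded below, and their correlations decay geometrically in the distance between the indices. By Chebyshev's inequality one of them occurs with probability $1-o(1)$, uniformly in $\mathcal J$. With probability $1-o(1)$, the oscillation of $Y$ on every cell is also at most $\ell^{1/2}\fl$.

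The noise is independent of the skeleton. By (B3), both statements therefore hold for the bridge part of $b^{-1}\log Z_s(\cdot,0)$, while its affine part contributes $o(\sqrt{x_j})$. Since $\sqrt{x_j}\ge\ell^{1/2}\ep^{-\delta/6}$, the cell at $x_j$ is suitable.

\step2 Let $u'$ be obtained from $u=u(0)$ by resampling the bridges in all the dead cells. Run both initial conditions with the same noise. The dead set does not depend on the bridges, so $u'$ and $u$ have the same joint law with the noise.

Given the skeleton, let $g=\sum_Eg_E$ be the Hoeffding decomposition with respect to the bridges, indexed by sets $E$ of cells. Conditionally on a skeleton as in Step 1,
\begin{equation}\label{hoef}
\E\big(g(u)-g(u')\big)^2=2\sum_E\|g_E\|^2\,\mathbb P(E\text{ contains a dead cell})\ge\sum_{E\ne\emptyset}\|g_E\|^2 .
\end{equation}
The right side is the conditional variance of $g$.

Outside a negligible event, all old and new bridges are bounded by $\ell^{1/2}\fl$. Then, for every $y$, the dead cells carry a fraction at most $N\exp(-\fl^3/C)$ of the integral in (B2). Hence the two solutions at time $s$ have heights that are negligibly close in the supremum norm.

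Put $\tilde G=e^{-\epsilon_0\cS}G$, where $\epsilon_0$ is a large power of $\ep$. Then $\|G-\tilde G\|^2\le C\epsilon_0\|g\|^2$. By the Cameron--Martin formula, $\tilde G$ is $\ep^{-C}$-Lipschitz with respect to periodic perturbations of the height, in the supremum norm. Thus $\tilde G(u(s))-\tilde G(u'(s))$ is negligible in $L^2$. Since $G(u(s))=\E[g(u)\mid u(s)]$, we obtain
\[
\E\big(g(u)-g(u')\big)^2\le C\,\E\big(g(u)-G(u(s))\big)^2+\ep^m\le C\big(\|g\|^2-\|\sP^*_{s_\ell}g\|^2\big)+\ep^m .
\]
Together with \eqref{hoef}, this bounds $\E\Var(g\mid\text{skeleton})$ by the right side of \eqref{losseq}.

\step3 Let $\Pi$ be the projection of $L^2(\R/N\Z)$ onto the functions that are constant on cells. Conditional expectation given the skeleton is its second quantization $\Gamma(\Pi)$. Let $\Pi'$ correspond to the grid shifted by $\ell/2$. Step 2 applies to both grids, and
\[
\la g,(1-\Gamma(\Pi\Pi'\Pi))g\ra\le3\|g-\Gamma(\Pi)g\|^2+2\|g-\Gamma(\Pi')g\|^2 .
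\]

Any two points at distance at most $\ell/2$ share a cell of one of the two grids. Hence, for $v\in L^2(\R/N\Z)$,
\[
\la v,\min(1,\ell^2k^2)v\ra\le\frac C\ell\iint_{|x-y|\le\ell/2}|v(x)-v(y)|^2\le C\big(\|v-\Pi v\|^2+\|v-\Pi'v\|^2\big).
\]
The right side is at most $C\la v,(1-\Pi\Pi'\Pi)v\ra$. Second quantization is monotone on positive contractions, so
\[
\Gamma(\Pi\Pi'\Pi)\le\exp\big(-\min(1,\ell^2\cS)/C\big).
\]
This proves \eqref{losseq}.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{sub}}

\step1 Apply Lemma \ref{loss} to $\sP_sg$ and integrate over $s$. The right side telescopes, and we get
\[
\int\la\sP_sg,\min(1,\ell^2\cS)\sP_sg\ra\,ds\le Cs_\ell\|g\|^2+\ngl .
\]
Let $\ell$ run over the numbers $N2^{-j}$ in $[\ep^{-2},L]$. Since $\ep L^{-3/2}\asymp1/t$,
\[
\ep\cS^{3/4}\le C\Big(\cS+\frac1t+\sum_\ell\ep\ell^{-3/2}\min(1,\ell^2\cS)\Big).
\]
We have $\ep\ell^{-3/2}s_\ell=\ep^{-3\delta/2}$, and $\delta$ is arbitrary. Together with (B1), this proves part (1).

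\step2 Put $\phi=(\partial_s-\cL_B)\psi$, and for $I=[s,s']$ let $\psi_I=\psi_{s'}-\sP_{s'-s}\psi_s$. Duhamel's formula reads
\[
\la g,\psi_I\ra=\int_I\la\sP^*_{s'-s''}g,\phi_{s''}\ra\,ds''.
\]
It holds for the Galerkin approximations, and it passes to the limit by (B1). Here we use that the Galerkin versions of $\cB\psi$ converge in the dual norm of $1+\cS$, which follows from the estimate in Lemma \ref{fock} below.

Taking $g=\psi_I$ and using part (1) gives
\begin{equation}\label{dual}
\|\psi_I\|\prec\|\phi{\bf 1}_I\|_-+\ngl .
\end{equation}
This is the claimed bound on the supremum.

\step3 For a time $s$ let $s^j=2^j\lfloor s/2^j\rfloor$. Then
\[
\psi_s-\sP_s\psi_0=\psi_{[s^0,s]}+\sum_{j\ge0}\sP_{s-s^j}\psi_{[s^{j+1},s^j]},
\]
and the sum has $O(\fl)$ nonzero terms.

Fix $j$. On each dyadic interval of length $2^j$, the $j$-th term is either zero or the free evolution of $\psi_I$, where $I$ is the preceding dyadic interval. By part (1) and \eqref{dual}, its $\|\cdot\|_+$ norm is $\prec\|\phi\|_-+\ngl$.

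The first term lives on unit intervals. There we use the ordinary energy estimate and $\cH\le C(1+\cS)$, which bound its norm by $C\|\phi\|_-$. This proves part (2).\qed

\section{Decoupling of the two modes}\label{S6}
In this section we prove Proposition \ref{P3}. We fix
\[
n=\ep^{-1/100},\qquad M=\ep^{-1/2}.
\]
The first parameter limits the chaos degree. The second separates oscillating triads from resonant ones.

\subsection{Graded estimates}
Put $e(k)=k^2+\ep|k|^{3/2}$. For an amplitude $\mathsf x$ define
\[
\Theta(\mathsf x)^2=\sup_{k_3\ne0,\ \sigma_3}\ \frac1{e(k_3)}\cdot\frac1N\sum_{1,2}\frac{|\mathsf x(1,2;3)|^2}{e(k_1)+e(k_2)} .
\]

\begin{lemma}\label{fock}
Let $|\mathsf x|\le C\ep|k_3|$. If $f$ and $g$ have degree at most $m$, then
\[
|\la f,\cX_+g\ra|\le C\,\Theta(\mathsf x)\,m^{3/4}\,\|\cH_0^{1/2}f\|\,\|\cH_0^{1/2}g\| .
\]
Moreover:
\begin{enumerate}
\item $\Theta(\mathsf x)\le C$;
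\item $\Theta(\mathsf x)\le C\ep^{1/2}$ if $\mathsf x$ is supported on $k_*\ge\ep$;
\item $\Theta(\mathsf x)\le CM^{-1/4}$ if $\mathsf x$ is supported on triads with $k_*\ge N^{-1/2}$ and $\min|k_i|\le k_*/M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal E=\sum e(k_j)a_j^\dagger a_j$. We have $\la f,\cX_+g\ra=N^{-1/2}\sum\mathsf x\,\la a_1a_2f,a_3g\ra$. The Cauchy--Schwarz inequality with weight $e(k_1)+e(k_2)$ bounds this by
\[
\Theta(\mathsf x)\,\big(2m\la f,\mathcal Ef\ra\la g,\mathcal Eg\ra\big)^{1/2}.
\]
By H\"older's inequality, $\sum_{i\le m}|k_i|^{3/2}\le m^{1/4}(\sum k_i^2)^{3/4}$. So $\mathcal E\le m^{1/4}\cH_0$ in degree at most $m$, which proves the first claim.

Always $e(k_1)+e(k_2)\ge e(k_*)/C$. Using $e(k)\ge\ep|k|^{3/2}$, we get
\[
\Theta^2\le C\sup_{k_3}|k_3|^{1/2}\,\frac1N\sum_{k_1}k_*^{-3/2},
\]
where the sum runs over the support of $\mathsf x$. This gives (1).

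In case (3), suppose first that $|k_3|\le k_*/M$. Then the sum is restricted to $|k_1|\ge M|k_3|/2$, and we gain a factor $M^{-1/2}$. Otherwise $|k_3|\asymp k_*$, and $k_1$ is confined to two intervals of length $C|k_3|/M$. We then gain a factor $1/M$.

For (2), use $e(k)\ge k^2$ to get $\Theta^2\le C\ep^2N^{-1}\sum\max(|k_1|,\ep)^{-2}\le C\ep$.
\end{proof}

The same argument without weights shows that, in degree at most $m$,
\begin{equation}\label{plain}
\|\cX_+\|\le Cm^{3/2}\sup|\mathsf x|\qquad\text{for amplitudes supported on }k_*<\pi .
\end{equation}

\subsection{A normal form}
The operator $e^{-\cN/n}$ is an Ornstein--Uhlenbeck operator. It suppresses high degrees, and it is also Markov. The second property lets us meet the $L^4$ assumption of Theorem \ref{sub}.

\begin{lemma}\label{nf}
Let $(\partial_s-\cL_G)g=\phi$ on $[0,Ct]$, where $\phi$ has degree at most $2$ and $\sup_s\|g_s\|_{L^8}\le\ep^{-C}$. Put $\psi=e^{-\cN/n}g$. Then
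\[
\|\psi\|_+\prec\|g_0\|+\|\phi\|_-+\ngl .
\]
If $\phi=0$, then also
\[
\sup_s\|\psi_s-\sP_s\psi_0\|\prec\ep^{1/400}\|g_0\|+\ngl .
\]
\end{lemma}

\begin{proof}
The part of $\psi$ of degree above $m=n\fl^2$ is negligible in every norm used below. We may therefore apply Lemma \ref{fock} with this $m$, and we omit negligible errors from the notation.

\step1 Conjugating the equation gives
\begin{equation}\label{conj}
(\partial_s-\cZ+\nu\cS)\psi=\big(e^{-1/n}\cX_+-e^{1/n}\cX_+^*\big)\psi+e^{-\cN/n}\phi .
\end{equation}

In a mixed triad exactly one sign differs from the other two. Let $k_\circ$ be the wave number that carries this sign. Call the triad \emph{oscillating} if $k_*\le\ep$ and $|k_\circ|>k_*/M$. Let $\mathcal R_+$ be the part of $\cX_+$ made of oscillating triads, and put $\mathcal R=\mathcal R_+-\mathcal R_+^*$.

The amplitude of $\cX_+-\mathcal R_+-\cB_+$ splits into four parts:
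\begin{itemize}
\item triads with $k_*>\ep$, covered by Lemma \ref{fock}(2);
\item triads with $k_*<N^{-1/2}$, which by \eqref{plain} have norm at most $Cm^{3/2}N^{-1/2}\le\ep/t$;
\item the remaining mixed triads, covered by Lemma \ref{fock}(3);
\item the remaining pure triads, for which $\Theta\le C\ep$ by Definition \ref{defG}(2).
\end{itemize}
Finally, removing the factors $e^{\pm1/n}$ in \eqref{conj} costs $Cm^{3/4}/n\prec\ep^{1/400}$. This is the largest of the errors. Therefore
\begin{equation}\label{res}
\|(\partial_s-\cL_B)\psi-\mathcal R\psi\|_-\prec\ep^{1/400}\|\psi\|_++\|\phi\|_- .
\end{equation}

\step2 The commutator with $\cZ$ multiplies $a_1^\dagger a_2^\dagger a_3$ by a number of modulus
\[
|\sigma_1k_1+\sigma_2k_2-\sigma_3k_3|=2|k_\circ| .
\]
Dividing the amplitude of $\mathcal R_+$ by this number defines $\cY_+$. Then $\cY=\cY_+-\cY_+^*$ satisfies $[\cZ,\cY]=\mathcal R$.

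The amplitude of $\cY_+$ is at most $C\ep M|k_3|/k_*$. Replacing $k_3$ by $k_1$ and $k_2$ multiplies an eigenvalue of $\cH$ by a factor between $1/2$ and $2(k_*/k_3)^2$. So, in the occupation basis, the matrices $\cH^{\pm1/2}\cY_+\cH^{\mp1/2}$ are dominated entrywise by an operator with amplitude $C\ep M$. By \eqref{plain},
\begin{equation}\label{Y}
\|\cY\|+\|\cH^{\pm1/2}\cY\cH^{\mp1/2}\|\le C\ep Mm^{3/2}\le\ep^{2/5}\qquad\text{in degree at most }m+2 .
\end{equation}

\step3 Put $\tilde\psi=\psi+\cY\psi$. The operator $\cY$ is a differential operator of order at most three, with polynomial coefficients. By the smoothing property of $e^{-\cN/n}$, we have $\|\tilde\psi_s\|_{L^4}\le\ep^{-C}$. Also
\[
(\partial_s-\cL_B)\tilde\psi=\big[(\partial_s-\cL_B)\psi-\mathcal R\psi\big]+\cY(\partial_s-\cZ)\psi+(\nu\cS-\cB)\cY\psi .
\]
By \eqref{conj}, \eqref{Y} and Lemma \ref{fock}(1), the last two terms have $\|\cdot\|_-$ norm at most $\ep^{1/3}\|\psi\|_++\|\phi\|_-$. With \eqref{res} we get
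\[
\|(\partial_s-\cL_B)\tilde\psi\|_-\prec\ep^{1/400}\|\psi\|_++\|\phi\|_- .
\]

Now Theorem \ref{sub} gives
\[
\|\psi\|_+\le2\|\tilde\psi\|_+\prec\|g_0\|+\ep^{1/400}\|\psi\|_++\|\phi\|_- .
\]
The middle term can be absorbed, which proves the first claim. The second claim follows from the supremum bound in Theorem \ref{sub} and \eqref{Y}.
\end{proof}

\subsection{Proof of Proposition \ref{P3}}
Put $r=L\ep^{-1/200}$. Split each height into a \emph{long} part, with $0<|k|\le1/r$, and a \emph{short} part, with $1/r<|k|<\pi$. For the Burgers equations, the remaining modes contribute $O(1)$ in $L^2$.

\step1 We show that the long parts contribute $o(1)$ to \eqref{fam}. At a fixed time, the increment of the long part over a distance $CL$ has variance $O(L^2/r)=o(L)$. It remains to compare two times along the line $x=\sigma s$.

Let $X$ be the long part of $h_\sigma$ at a fixed point, and put $X_s=e^{s\cZ}X$. In the Gaussian chain, the mean square increment along the line over a time $s$ is $-2\la X_s,g_s\ra$, where
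\[
g_s=e^{s\cL_G}X-X_s .
\]
The function $g$ starts from zero and solves the equation of Lemma \ref{nf} with $\phi=(\cX_+-\nu\cS)X_s$. Put
\[
E=t\la X,\cH_0X\ra\le Ct\big(r^{-1}+\ep r^{-1/2}\big)\le CL\ep^{1/400}.
\]
By Lemma \ref{fock}, $\|(\cX_+\pm\nu\cS)X_\cdot\|_-^2\le CE$. Hence $\|e^{-\cN/n}g\|_+^2\prec E$.

On the other hand,
\[
-\frac d{ds}\la X_s,g_s\ra=\nu\la X_s,\cS X_s\ra+\la(\cX_++\nu\cS)X_s,g_s\ra .
\]
Only the degrees $1$ and $2$ of $g$ appear here. Integrating, we find that $|\la X_s,g_s\ra|\prec E$, so the mean square increment is $o(L)$.

For the Burgers equations the same argument applies. There the bound on $g$ comes directly from Theorem \ref{sub}(2), with $\psi_s=X_s$.

\step2 The characteristic function of the short parts is a combination of correlations $\cC$, with observables $\Phi_j=\cos(\zeta_j\cdot u+\alpha_j)$ such that $|\zeta_j|^2\le Cr/L$. By Mehler's formula, for $|g|\le1$,
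\[
\|e^{-\cN/n}(\Phi_jg)-\Phi_je^{-\cN/n}g\|\le C|\zeta_j|n^{-1/2}\le C\ep^{1/400}.
\]
By Lemma \ref{nf}, uniformly in $|g|\le1$ and $s\le Ct$,
\[
\|e^{-\cN/n}e^{s\cL_G}g-\sP_se^{-\cN/n}g\|\to0 .
\]

The correlation $\cC(\cL_G)$ is the mean of a product of $J$ multiplications and $J$ semigroups, applied to the constant $1$. Applying $e^{-\cN/n}$ on the left does not change the mean. We commute it to the right using the last two displays, until it acts on $1$. This turns $\cC(\cL_G)$ into $\cC(\cL_B)+o(1)$.\qed

\section{Appendix: sharing the noise between stretch and momentum}\label{S7}
Here we prove Proposition \ref{P1}. The Hamiltonian flow exchanges $q$ and $p$ rapidly, so only the total strength of the noise should matter. We make this precise with a hypocoercive functional in the sense of \cite{Vil}. Put $\cD=\Lambda^{-1/2}\nabla$.

\begin{lemma}\label{hypo}
Let $\partial_s\phi=\cL_\alpha\phi$ or $\partial_s\phi=\cL^*_\alpha\phi$, where $\phi_0$ is smooth with bounded derivatives. If $\alpha=0$, then
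\[
\sup_s\|\cD\phi\|^2+\int\big(\|\nabla\cD\phi\|^2+\|\Lambda^{1/2}\nabla\phi\|^2\big)ds\prec\|\cD\phi_0\|^2+\ep\|\phi_0\|^2 .
\]
If $\alpha=1$, then
\[
\sup_s\big(\|\cD\phi\|^2+\|\cD^2\phi\|^2\big)+\int\big(\|\nabla\phi\|^2+\|\nabla\cD\phi\|^2\big)ds\le C\big(\|\phi_0\|^2+\|\cD\phi_0\|^2+\|\cD^2\phi_0\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $\varsigma=1$ for $\cL_\alpha$ and $\varsigma=-1$ for $\cL_\alpha^*$. The gradient $v=(a,b)=(\nabla_Q\phi,\nabla_P\phi)$ solves the same equation as $\phi$, with the additional term
\begin{equation}\label{jac}
\mathsf Kv=\big(-\varsigma\,\partial W''b+\nu(1-\alpha)\,\partial W''\partial a,\ \ -\varsigma\,\partial a+\nu(1+\alpha)\,\partial^2b\big).
\end{equation}

Let $\alpha=0$. The operator $\Lambda^{-1}\partial$ is bounded, and $\|W''-1\|_\infty\prec\ep$. Hence $\Lambda^{-1}v\cdot\mathsf Kv$ equals $-\nu|\Lambda^{1/2}v|^2$, up to an error $\prec\ep|v|^2$. Differentiate $\|\cD\phi\|^2$ in time and use $\int\|v\|^2ds\le C\|\phi_0\|^2$. This gives the first claim.

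Let $\alpha=1$. Define a constant symmetric matrix $\mathsf M$ by
\[
v\cdot\mathsf Mv=|\Lambda^{-1/2}v|^2+\varsigma\,a\cdot\partial^{-1}b .
\]
Then $\frac12\Lambda^{-1}\le\mathsf M\le\frac32\Lambda^{-1}$. When $W''=1$, the time derivative of the second term under \eqref{jac} is $|b|^2-|a|^2+2\nu\varsigma\,a\cdot\partial b$. Since $\mathsf M\partial$ is bounded, for small $\ep$ we obtain
\[
2\,\mathsf Mv\cdot\mathsf Kv\le-\tfrac12|a|^2+C|b|^2 .
\]

Put $\tilde\cD=\mathsf M^{1/2}\nabla$. Apply this inequality to the gradient, and to each index of the Hessian. The equation for the Hessian has one more term, which involves $W'''$. We get
\begin{align*}
\partial_s\|\phi\|^2&=-4\nu\|\nabla_P\phi\|^2,\\
\partial_s\|\tilde\cD\phi\|^2&\le-4\nu\|\nabla_P\tilde\cD\phi\|^2-\tfrac12\|\nabla_Q\phi\|^2+C\|\nabla_P\phi\|^2,\\
\partial_s\|\tilde\cD^2\phi\|^2&\le-\|\nabla_Q\tilde\cD\phi\|^2+C\|\nabla_P\tilde\cD\phi\|^2+C\|W'''\|_\infty\|\nabla\phi\|\,\|\nabla\tilde\cD\phi\| .
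\end{align*}
A linear combination with rapidly decreasing weights gives the second claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
We have $|\cD\Phi_j|+|\cD^2\Phi_j|\prec L^{-1/2}$. So Lemma \ref{hypo} can be applied successively on the intervals between the times $s_j$. Its first part gives the last statement of the proposition.

Now let $f$ be the forward function of $\cL_1$, and let $g$ be the backward function of $\cL_0$. The quantities
\[
\sup_s\|\cD f\|,\qquad\int\|\nabla f\|^2,\qquad\int\|\nabla\cD f\|^2,\qquad\int\|\nabla g\|^2
\]
are bounded. The quantities
\[
\sup_s\|\cD g\|,\qquad\int\|\nabla\cD g\|^2,\qquad\int\|\Lambda^{1/2}\nabla g\|^2
\]
tend to zero.

The integrand in \eqref{tele} is $\nu(\la\nabla_Qf,\nabla_Qg\ra-\la\nabla_Pf,\nabla_Pg\ra)$. Put $I=\la\nabla_Qf,\partial^{-1}\nabla_Pg\ra$. By \eqref{jac},
\begin{align*}
\partial_sI={}&\la\nabla_Qf,\nabla_Qg\ra-\la W''\nabla_Pf,\nabla_Pg\ra-\nu\la\nabla_Qf,\partial\nabla_Pg\ra\\
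&+\nu\big\la(\nabla_Q^*\nabla_Q-\nabla_P^*\nabla_P)\nabla_Qf,\ \partial^{-1}\nabla_Pg\big\ra .
\end{align*}
Thus the integrand differs from $\nu\,\partial_sI$ by at most
\[
C\|W''-1\|_\infty\|\nabla f\|\,\|\nabla g\|+C\|\nabla f\|\,\|\Lambda^{1/2}\nabla g\|+C\|\nabla\cD f\|\,\|\nabla\cD g\| .
\]
The time integral of this expression tends to zero. Finally, $|I|\le\|\cD f\|\,\|\cD g\|\to0$ at the endpoints of each interval. Hence $\cC(\cL_1)-\cC(\cL_0)\to0$.
\end{proof}

\end{document}
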